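\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\pw}{\operatorname{pw}}
\newcommand{\vis}{\operatorname{vis}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\title{Approximating Pathwidth in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pathwidth and cutwidth measure how much boundary must be exposed at once
when a graph is swept from end to end. We show that for planar graphs both
can be approximated within a constant factor in polynomial time, improving
the known factor of $O(\log n)$. The method is a recursive dissection
in which the exposed boundary is charged to a certified lower bound
on width. For cutwidth it covers every class of graphs with an excluded
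minor, and in arbitrary graphs it gives a factor polylogarithmic in the optimum.
\end{abstract}

\section{Pathwidth and cutwidth}

Let $G=(V,E)$ be a finite graph with $n$ vertices. Parallel edges are allowed
and loops are not. For disjoint $A,B\subseteq V$ let $e(A,B)$ be the number of
edges between $A$ and $B$, and put
$$f(A):=e(A,V\sm A).$$
The function $f$ is submodular, and both $f(A\cup B)$ and $f(A\sm B)$ are at
most $f(A)+f(B)$. Moving a set $A$ from one side of a partition to the other
adds at most $f(A)$ crossing edges.

The \emph{width} of an ordering of $V$ is the largest value of $f$ on an
initial segment. The \emph{cutwidth} $\cw(G)$ is the least width of an
ordering. For $Z\subseteq V$ we write $\cw(Z)$ for the cutwidth of the induced
subgraph $G[Z]$, so that $\cw(Z)\le\cw(G)$.

A \emph{path decomposition} assigns a closed interval $I_v\subseteq\mathbb R$
to each vertex so that the intervals of adjacent vertices meet. Its width is
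one less than the largest number of intervals through a point. The least such
width is the \emph{pathwidth} $\pw(G)$.

Both invariants are relatives of filling length. If the faces of a plane graph
are removed one at a time, then the cutwidth of the dual graph is the best
possible bound on the length of the frontier between the removed and the
remaining faces. For filling length \cite{GR} that frontier is a single based
loop. Here it may have many components, as it may for the fragmenting filling
length of \cite{BR}.

\section{The approximation problem}

An algorithm has \emph{ratio} $r$ if it runs in polynomial time and produces
an ordering, or a path decomposition, whose width is at most $r$ times the
optimum. Here is what is known.

\medskip
\noindent\textbf{Examples}
\begin{enumerate}
\item Computing either invariant is NP-hard, even for planar graphs of maximum
degree three \cite{MS}. A recent preprint of Bonnet \cite{Bonnet} rules out
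every constant ratio for arbitrary graphs, unless $\mathrm P=\mathrm{NP}$.

\item Cutting recursively along balanced separators loses a factor $\log n$
on top of the ratio for finding the separators \cite{BGHK,LR}. When a minor is
excluded, the latter ratio is constant \cite{FHL,KPR}. This gives ratio
$O(\log n)$ for both invariants in planar graphs. For arbitrary graphs Bansal,
Katzelnick and Schwartz \cite{BKS} obtain $\log^{1+o(1)}n$.

\item Pathwidth can be computed in polynomial time when the treewidth is
bounded \cite{BK}. Groenland, Joret, Nadara and Walczak \cite{GJNW} achieve
ratio $O(t\sqrt{\log t})$ for treewidth $t$. Theirs is the work closest to
ours. It also builds a decomposition together with a lower bound, but each
separator, of size about $t$, raises that lower bound by only one.
\end{enumerate}

A planar graph can have treewidth of order $\sqrt n$, so these results leave
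open whether planar pathwidth, or planar cutwidth, has a constant ratio. To
our knowledge nothing better than $O(\log n)$ was known for either.
Theorem~\ref{main} answers both questions.

\section{Shelling of weighted rooted trees}

Gersten and Riley \cite[Lemma 1]{GR} take a binary tree apart from the root,
always treating the smaller subtree first. Whenever a sibling is left visible,
the log of the size of the current subtree drops by about one. So only
logarithmically many nodes are ever visible. Our accounting is similar, but
we weight nodes by their boundaries and let an abstract \emph{level} play the
part of the logarithm.

A \emph{dissection} is a finite rooted tree whose nodes are nonempty subsets
of $V$. The children $Z_1,\dots,Z_r$ of an internal node $Z$ are ordered and
partition $Z$, and no leaf spans an edge. An edge joining $Z_p$ to $Z_q$, where
$p<q$, is \emph{visible} at the children $Z_i$ with $p\le i\le q$. Let
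$\vis(Z)$ be the largest number of such edges visible at one child of $Z$.

\begin{lemma}\label{shell}
Let $\Lambda\ge1$. Suppose that each node of a dissection has an integer
level. Suppose that each internal node $Z$, with level $k$ and $\ell=f(Z)$, has
$k\ge1$ and satisfies one of the following.
\begin{enumerate}
\item[(a)] Each child $Z'$ has level $k$ and $f(Z')\le\ell-\vis(Z)$.
\item[(b)] We have $\vis(Z)\le\Lambda\ell$. Each child $Z'$ either has level $k$
and $f(Z')\le\ell/2$, or has level $k-\ell$ and $f(Z')\le\Lambda\ell$.
\end{enumerate}
Then, for each internal node $Z$, listing the leaves below it from left to
right gives an ordering of $G[Z]$ of width at most $2\Lambda(\Lambda k+\ell)$.
Moreover $\Lambda k+\ell$ does not increase from a node to its children.
\end{lemma}

\noindent\emph{Proof.} Consider an initial segment and the branch leading to
the leaf that contains its last vertex. Every edge leaving the segment is
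visible at a node of this branch. So it is enough to bound the sum of $\vis$
along a branch.

On passing to a child, $\Lambda k+\ell$ falls by at least $\vis(Z)$ in case (a),
and by at least $\ell/2$ in case (b). In both cases $\vis(Z)$ is at most
$2\Lambda$ times the fall. At the last internal node of the branch we have
$\vis\le\Lambda\ell\le2\Lambda(\Lambda k+\ell)$. Adding these inequalities gives
the result. \done

\noindent\emph{Remark.} The analogue of the level in \cite{GR} is $\log_2$ of the number of
nodes, which can be large when the width is small. We shall arrange that the
process can get stuck at level $k$ only if the cutwidth is at least
proportional to $k$.

\section{A bound on the approximation ratio}

\noindent\textbf{Definition} A set $Z\subseteq V$ is \emph{$\alpha$-linked} if
every partition $(A,B)$ of $Z$ satisfies
$$\min\{f(A),f(B)\}\le\alpha\,e(A,B).$$
An \emph{$\alpha$-splitter} is a polynomial-time procedure which, given $Z$,
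either reports correctly that $Z$ is $\alpha$-linked, or partitions $Z$ into
nonempty sets $A,B$ with $f(A),f(B)\le f(Z)-e(A,B)$.

\medskip
Splitting into well-linked sets is a standard device; see for example
\cite{Racke}. Splitters are obtained as follows. If $G[Z]$ is disconnected,
split off a component. Otherwise put $b(A)=e(A,V\sm Z)$ and minimise
$e(A,B)/\min\{b(A),b(B)\}$ to within a factor $\rho$. Recall that
$f(A)=b(A)+e(A,B)$. If the quotient found is at most $1/2$, the partition is as
required. If not, $Z$ is $(2\rho+1)$-linked.

\medskip
\noindent\textbf{Examples}
\begin{enumerate}
\item For graphs with no $K_h$ minor, Klein, Plotkin and Rao \cite{KPR}
approximate the sparsest cut with uniform vertex weights within a factor
depending only on $h$. The weights $b$ reduce to this case: attach to each $v$
a large multiple of $b(v)$ pendant vertices, by edges of very large capacity.
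So there is an $\alpha$-splitter with $\alpha=\alpha(h)$.

\item In any graph, Leighton and Rao \cite{LR} approximate the weighted
sparsest cut within $O(\log p)$, where $p$ vertices have nonzero weight. So
for the sets with $f(Z)\le L$ there is an $O(\log(L+1))$-splitter.
\end{enumerate}

\begin{thm}\label{main}
There are polynomial-time approximation algorithms
\begin{enumerate}
\item[(i)] for the pathwidth of planar graphs, with constant ratio;
\item[(ii)] for the cutwidth of graphs with no $K_h$ minor, with ratio
depending only on $h$;
\item[(iii)] for the cutwidth of arbitrary graphs, with ratio
$O(\log^{16}(\cw(G)+2))$.
\end{enumerate}
\end{thm}

Part (i) is deduced from part (ii) in Section 5. Parts (ii) and (iii) come from
a more precise statement. For an integer $\alpha\ge3$ put
$$\beta=\frac1{10^4\alpha^3},\qquad \eps=\beta^2,\qquad
\Lambda=\frac{7\alpha^2}{\beta}.$$

\begin{propn}\label{prop}
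Let $G$ be a connected graph with at least one edge, in which every edge has
an end of degree two. Let $k_0\ge1$ be an integer, and suppose we have an
$\alpha$-splitter for the sets with $f(Z)\le\Lambda k_0+2$. In time polynomial
in $|E|$, $k_0$ and $\alpha$, we can either find an ordering of width at most
$2\Lambda(\Lambda k_0+2)+2$, or report correctly that $\cw(G)\ge\eps(k_0-1)$.
\end{propn}

To deduce (ii) and (iii), treat the components separately and subdivide every
edge once. Subdivision creates no $K_h$ minor when $h\ge4$, as we may assume.
It does not increase the cutwidth, since each new vertex can be placed between
its neighbours. Deleting the new vertices from an ordering gives an ordering
of the original graph of no greater width.

Now try $k_0=1,2,\dots$ until an ordering is found, which happens once
$\eps(k_0-1)>|E|$ at the latest. For (ii) use $\alpha=\alpha(h)$. For (iii) use
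$\alpha=\lceil c\log(k_0+1)\rceil$; as $\Lambda=O(\alpha^5)$, the required
splitter exists when $c$ is a large constant. At the first success, the failure
at $k_0-1$ shows that $k_0=O(\alpha^6\cw(G))$, and this is trivial if $k_0=1$.
So the width is $O(\alpha^{16}\cw(G))$. In case (iii) the same estimate gives
$\alpha=O(\log(\cw(G)+2))$.

\medskip
For the rest of this section $G$ is as in Proposition~\ref{prop}. In
particular $f(Z)\ge1$ for every nonempty proper subset $Z$ of $V$. Our lower
bounds are carried by the following sets.

\medskip
\noindent\textbf{Definition} Let $k$ be an integer. A \emph{$k$-core} is a
nonempty, proper, $\alpha$-linked subset $K$ of $V$ such that
$$\cw(K\sm X)\ge\eps\,(k+f(K)-2)\quad
\text{whenever }X\subseteq K\text{ and }f(X)\le\beta f(K).$$

If a $k$-core exists then $\cw(G)\ge\eps(k-1)$. If $k\le0$, a single vertex of
degree two is a $k$-core.

A core may lie only partly in the set that we are dissecting. The first lemma
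deals with this, using the trimming argument of Saranurak and Wang \cite{SW}.

\begin{lemma}\label{trim}
Let $K$ be a $j$-core, let $Z\subseteq V$, and put $e_K=e(K\cap Z,K\sm Z)$. In
polynomial time we can partition $K\cap Z$ into sets $Q$ and $N$ such that
$f(Q)\le5\alpha^2e_K/\beta$ and the following holds. Either $N$ is empty, or
$N$ is $4\alpha$-linked and
\begin{equation}\label{robust}
\cw(N\sm X)\ge\eps\,(j-2+f(N)/2)\quad
\text{whenever }X\subseteq N\text{ and }f(X)\le\beta f(N)/4 .
\end{equation}
\end{lemma}

\noindent\emph{Proof.} If $f(K\cap Z)\le5\alpha^2e_K/\beta$, take
$N=\emptyset$. Otherwise $f(K)\ge4\alpha^2e_K/\beta$, and
$f(K\sm Z)\le\alpha e_K$ because $K$ is $\alpha$-linked. Write
$b(A)=e(A,V\sm K)$. By a minimum cut computation choose $N\subseteq K\cap Z$
minimising
$$\psi(N)=e(N,K\sm N)+\frac{b(K\sm N)}{2\alpha}.$$
Then
$$f(K\sm N)\le2\alpha\,\psi(N)\le2\alpha\,\psi(K\cap Z)
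\le2\alpha^2e_K\le\beta f(K)/2 .$$
Hence $Q=(K\sm N)\sm(K\sm Z)$ has $f(Q)\le3\alpha^2e_K$, and $f(N)\le2f(K)$.
Applying the definition of a core to $X\cup(K\sm N)$ gives (\ref{robust}).

Let $(A,B)$ be a partition of $N$ with $b(A)\le b(B)$. Then
$f(A)\le f(K\sm A)$, so $f(A)\le\alpha\,e(A,B)+\alpha\,e(A,K\sm N)$. The
inequality $\psi(N)\le\psi(B)$ says that
$e(A,K\sm N)\le e(A,B)+b(A)/(2\alpha)$. Thus
$f(A)\le2\alpha\,e(A,B)+f(A)/2$, and $N$ is $4\alpha$-linked. \done

For the next two lemmas fix an integer $k$ and a nonempty proper
$\alpha$-linked set $Z$. Put
$$\ell=f(Z),\qquad \eta=208\,\alpha\beta\ell\le\ell .$$
Fix also a family of disjoint nonempty subsets of $Z$, called
\emph{terminals}, each $4\alpha$-linked and satisfying (\ref{robust}) with
$j=k-\ell$. A subset of $Z$ is \emph{closed} if it splits no terminal. Let $H$ be
$G[Z]$ with each terminal contracted to a vertex.

Consider the terminals with $f\le4\ell$. A \emph{chain} is a family of these of
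one of three kinds:
\begin{itemize}
\item the empty family;
\item a single terminal;
\item two terminals $s,t$ joined by more than $3\eta$ edge-disjoint paths in
$H$, together with all their gates.
\end{itemize}
Here a \emph{gate} is a terminal $N\ne s,t$ with $f(N)\le4\ell$ such that at most
$\eta$ edges suffice to separate $s$ from $t$ in $H-N$. All chains can be
listed in polynomial time.

\begin{lemma}\label{chain}
Given a nonempty chain, in polynomial time we can number its members
$N_1,\dots,N_m$ and find closed sets
$\emptyset=Y_0\subseteq\dots\subseteq Y_m=Z$ with
$N_i\subseteq Y_i\sm Y_{i-1}$ and $e(Y_i,Z\sm Y_i)\le5\ell$.
\end{lemma}

\noindent\emph{Proof.} We may assume the chain is of the third kind. For each
gate $N$ choose a vertex set $L(N)$ of $H-N$ that contains $s$ but not $t$ and is
left by at most $\eta$ edges of $H-N$. A simple path from $s$ to $t$ avoiding
these edges passes through $N$, and its vertices in $L(N)$ are exactly those
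before $N$.

There are more than $3\eta$ edge-disjoint paths, so for any three gates one
path avoids all three sets of edges. It follows that the relation
$N'\in L(N)$ linearly orders the gates. Number the chain in this order, with
$s$ first and $t$ last.

For $i<m$ some closed set contains $N_1,\dots,N_i$, contains no later member,
and is left by at most $\eta+4\ell$ edges of $G[Z]$. It is $N_1$ if $i=1$, and
$L(N_i)\cup N_i$ otherwise. Let $Y_i$ be the smallest source side of a minimum
cut in $H$ between $N_1,\dots,N_i$ and the later members. By submodularity
$Y_i\cap Y_{i+1}$ is also such a side, so $Y_i\subseteq Y_{i+1}$. \done

The next lemma is the main step. It is a many-path version of Parsons'
argument \cite{Parsons} that three wide branches of a tree force extra width.
While a narrow ordering is crossing one terminal it can cut little else, and
so that terminal nearly separates the earlier terminals from the later ones.

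\begin{lemma}\label{step}
If $Z$ is not a $k$-core, then there are a chain and a closed set $T$ with
\begin{equation}\label{test}
f(T)+\beta\sum_N f(N)\le\ell/2,
\end{equation}
where the sum is over the terminals that are neither in the chain nor
contained in $T$.
\end{lemma}

\noindent\emph{Proof.} There is a set $X_0\subseteq Z$ with $f(X_0)\le\beta\ell$
such that $G[U]$, where $U=Z\sm X_0$, has an ordering of width less than
$\eps(k+\ell-2)$. Let $S_\tau$ consist of the first $\tau$ vertices of $U$.

Put $a=4\alpha$. To \emph{round} a set $Y\subseteq Z$, take each terminal $N$
and move whichever of $N\cap Y$ and $N\sm Y$ has the smaller value of $f$ to the
other side. The result is closed. The set moved for $N$ has $f$ at most
$a\,e(N\cap Y,N\sm Y)$.

\medskip
\noindent\emph{Step 1. Terminals damaged by $X_0$.} Round $X_0$ to obtain $X_1$.
Then $f(X_1)\le(1+a)\beta\ell\le\eta$. Call a terminal $N$ outside $X_1$
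\emph{good} if
$$f(N\cap X_0)\le\frac{\beta f(N)}{24a},$$
and \emph{spoilt} otherwise. The sum of $f(N\cap X_0)$ over the terminals
outside $X_1$ is at most $a\beta\ell$. Therefore
\begin{equation}\label{spoilt}
\beta\sum_{N\text{ spoilt}}f(N)\le24a^2\beta\ell\le\ell/4 .
\end{equation}

\noindent\emph{Step 2. A time for each good terminal.} Let $N$ be good. Call a
subset of $N$ \emph{slight} if it lies in some $A\subseteq N$ with
$f(A)\le\beta f(N)/12$. Let $\tau^-$ be the last $\tau$ for which $N\cap S_\tau$
is slight, and $\tau^+$ the first for which $N\cap(U\sm S_\tau)$ is slight. Let
$X$ be the union of $N\cap X_0$ and the two corresponding sets $A$. Then
$f(X)\le\beta f(N)/4$. So $N\sm X$ is nonempty, and it lies in
$S_{\tau^+}\sm S_{\tau^-}$.

Apply (\ref{robust}) to the induced ordering of $N\sm X$. We obtain a time
$\tau(N)\in(\tau^-,\tau^+]$, the position of a vertex of $N$, such that at least
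$\eps(k-\ell-2+f(N)/2)$ edges of $G[N\cap U]$ leave $S_{\tau(N)}$. Comparing
with the width of the ordering gives $f(N)\le4\ell$, and also
\begin{equation}\label{few}
\text{at most $2\eps\ell$ edges of $G[U]$ not inside $N$ leave $S_{\tau(N)}$.}
\end{equation}
The times $\tau(N)$ are distinct. Number the good terminals $M_1,M_2,\dots$ in
order of time.

\medskip
\noindent\emph{Step 3. Each good terminal nearly separates.} We claim that for
each $j$ there is a partition of $Z$ into closed sets $L_j,M_j,R_j$ with
$e(L_j,R_j)\le\eta$, such that $M_i\subseteq L_j$ for $i<j$ and
$M_i\subseteq R_j$ for $i>j$.

Start with $Y=S_{\tau(M_j)}\sm M_j$. By (\ref{few}), it is left by at most
$2\eps\ell+\beta\ell\le2\beta\ell$ edges of $G[Z\sm M_j]$. After rounding, this
number is at most $2(1+a)\beta\ell$.

Suppose that rounding puts $M_i$ on the wrong side. If $i<j$, the set moved was
$M_i\cap S_{\tau(M_j)}$. If $i>j$, it contained $M_i\cap(U\sm S_{\tau(M_j)})$. By
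the choice of $\tau(M_i)$, the set moved was not slight in either case. Let
$c_i$ count the edges of $G[M_i\cap U]$ that leave $S_{\tau(M_j)}$. Then
$$\frac{\beta f(M_i)}{12}<a\,e(M_i\cap Y,M_i\sm Y)
\le a\,c_i+a\,f(M_i\cap X_0)\le a\,c_i+\frac{\beta f(M_i)}{24}.$$
By (\ref{few}), the sum of $f(M_i)$ over these misplaced terminals is at most
$48a\eps\ell/\beta=48a\beta\ell$. Move them to their correct sides. At most
$52a\beta\ell=\eta$ edges now cross, and the claim follows.

\medskip
\noindent\emph{Step 4. The set $T$.} Call $M_j$ \emph{remote} if it lies in a
closed set $A_j$ with $f(A_j)\le3\alpha\eta$. In that case at most $4\alpha\eta$
edges cross the partition $(L_j\cup A_j,\,R_j\sm A_j)$ of $Z$. As $Z$ is
$\alpha$-linked, either
$$f(L_j\cup A_j)\le4\alpha^2\eta\qquad\text{or}\qquad
f(R_j\cup A_j)\le f(R_j\sm A_j)+f(A_j)\le7\alpha^2\eta .$$
Take $L_j\cup A_j$ for the largest remote index with the first property, and
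$R_j\cup A_j$ for the smallest remote index with the second, when these exist.
Let $T$ be the union of these sets with $X_1$. Then $T$ is closed, it contains
every remote terminal, and $f(T)\le12\alpha^2\eta\le\ell/4$.

\medskip
\noindent\emph{Step 5. The chain.} If at most one good terminal is not remote,
the good terminals that are not remote form a chain. Otherwise let $s$ and $t$
be the first and last of them. If at most $3\eta$ edges separated $s$ from $t$ in
$H$, then one of the two would be remote, because $Z$ is $\alpha$-linked. So, by
Menger's theorem, $s$ and $t$ define a chain. By Step 3 every good terminal
between them is a gate.

In either case a terminal that is neither in the chain nor in $T$ is spoilt.
Now (\ref{test}) follows from (\ref{spoilt}). \done

\noindent\emph{Proof of Proposition~\ref{prop}.} For each level $k$ we keep a
family $\mathcal K_k$ of disjoint $k$-cores, initially empty. Fix a vertex $x_0$
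of degree two. We try to build a dissection as in Lemma~\ref{shell}, with root
$V\sm\{x_0\}$ at level $k_0$. The families do not change during an attempt, and
we maintain the following condition.
\begin{quote}
$(*)$ A node of level $k$ that spans an edge is either disjoint from all
members of $\mathcal K_k$, or is a proper subset of one of them.
\end{quote}
To a node $Z$ of level $k$, with $\ell=f(Z)$, apply the first of these rules that
is available.
\begin{enumerate}
\item If $Z$ spans no edge, it is a leaf.
\item If $k\le0$, stop the attempt. A vertex of degree two in $Z$ is a $k$-core.
\item If the splitter partitions $Z$, the two parts are its children, at level
$k$. Condition (a) of Lemma~\ref{shell} holds.
\item Now $Z$ is $\alpha$-linked. Apply Lemma~\ref{trim} to each
$K\in\mathcal K_{k-\ell}$, obtaining $Q_K$ and $N_K$. Take the nonempty sets
$N_K$ as terminals. For each chain minimise the left side of (\ref{test}) over
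closed sets $T$. If (\ref{test}) never holds, stop the attempt: $Z$ is a
$k$-core by Lemma~\ref{step}. Otherwise define children as below.
\end{enumerate}
The minimisation in rule 4 is a minimum cut problem. The sink is $V\sm Z$, and
the source is joined to each terminal $N$ outside the chain with capacity
$\beta f(N)$.

Suppose that a chain and a set $T$ satisfy (\ref{test}). The first children of
$Z$ are $T$, the sets $Q_K\sm T$, and the terminals occurring in the sum in
(\ref{test}). Let $P$ be their union. Take $N_i$ and $Y_i$ from
Lemma~\ref{chain}; for the empty chain take $m=1$, $N_1=\emptyset$ and $Y_1=Z$.
The remaining children come in blocks $i=1,\dots,m$, the $i$th block being
$$(Y_i\sm Y_{i-1})\sm(P\cup N_i),\qquad N_i\sm P .$$
Omit empty sets. Finally, whenever a child other than $T$ is a terminal $N$
spanning an edge, choose $x\in N$ of degree two and replace $N$ by the
consecutive children $\{x\}$ and $N\sm\{x\}$. Give $T$ level $k$ and all other
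children level $k-\ell$.

Children at level $k$ inherit $(*)$ from $Z$. The first set in each block misses
all members of $\mathcal K_{k-\ell}$. Each $Q_K$ is a proper subset of $K$,
since $K\subseteq Z$ forces $f(Q_K)=0$. Terminals spanning an edge have been
split. So $(*)$ is preserved.

We check condition (b) of Lemma~\ref{shell}. The cores in
$\mathcal K_{k-\ell}$ are disjoint, so $\sum e_K\le\ell$. Hence the number of
edges that join different children and have an end in $P$ is at most
$$\frac\ell2+\frac{5\alpha^2\ell}{\beta}+\frac{\ell}{2\beta}
\le\frac{6\alpha^2\ell}{\beta},$$
not counting edges inside a split terminal. At most two edges of the latter
kind are visible at any child. Any other edge visible in block $i$ leaves
$Y_{i-1}$, $Y_i$ or $N_i$, and there are at most $14\ell$ of these. Thus
$$\vis(Z)\le6\alpha^2\ell/\beta+16\ell\le(\Lambda-1)\ell .$$
Each child has $f\le\vis(Z)+\ell\le\Lambda\ell$, and $f(T)\le\ell/2$. This
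proves (b). As $\Lambda k+\ell$ does not increase along a branch, the splitter
is only used on sets with $f(Z)\le\Lambda k_0+2$.

If an attempt is completed, Lemma~\ref{shell} gives an ordering of
$V\sm\{x_0\}$. Appending $x_0$ gives an ordering of $G$ of the required width.
If an attempt stops with a $k_0$-core, report that $\cw(G)\ge\eps(k_0-1)$.
Suppose it stops with a $k$-core $K'$, where $k<k_0$. By $(*)$, either $K'$ is
disjoint from all members of $\mathcal K_k$, and we add it to the family, or it
is a proper subset of a member, which it replaces. Then we start a new attempt.

It remains to bound the time. All levels lie between $-|E|$ and $k_0$. Each
family gains at most $n$ members, and each member shrinks at most $n$ times. So
there are polynomially many attempts. Within an attempt, each child is smaller
than its parent or has lower level, and the nodes at a given depth are
disjoint. So there are $O(n(n+k_0))$ nodes, each treated in polynomial time.
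\done

\section{Examples}

We first prove part (i) of Theorem~\ref{main}. After that come some
applications and an open question.

Parallel edges do not affect pathwidth, so let $G$ be a connected simple planar
graph with at least one edge. Embed it so that, for each vertex $v$, the edges
from $v$ into any one component of $G-v$ are consecutive around $v$. This is
achieved by embedding the blocks separately and placing them side by side at
each cut vertex.

An \emph{angle} is a corner between consecutive edges at a vertex, and these
edges are its \emph{sides}. The \emph{medial graph} $M$ has a vertex for each
edge of $G$ and an edge for each angle, with loops discarded. It is planar. For
$F\subseteq E$ let $\mu(F)$ count the angles with exactly one side in $F$. This
is the function $f$ of the graph $M$.

\begin{propn}\label{medial}
An ordering of $M$ of width $w$ yields, in polynomial time, a path
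decomposition of $G$ of width at most $w+1$. Conversely
$\cw(M)=O(\pw(G))$.
\end{propn}

Applying Theorem~\ref{main}(ii) to $M$ therefore proves Theorem~\ref{main}(i).
Seymour and Thomas \cite{ST} used the medial graph in this way for branchwidth,
and Fomin and Thilikos \cite{FT} used it for the pathwidth of $3$-connected
graphs. Separators of size one or two need extra care, as in \cite{Biedl}. Here
the embedding must be chosen without knowing a good path decomposition.

For $D\subseteq V$ let $\partial D$ be the set of neighbours of $D$ outside $D$,
and let $E(D)$ be the set of edges with an end in $D$. Let $S$ consist of one or
two vertices. An \emph{$S$-component} is a component $D$ of $G-S$ with
$\partial D=S$. The $S$-components can be numbered $D_1,D_2,\dots$ so that
\begin{equation}\label{runs}
\mu\bigl(E(D_i\cup D_{i+1}\cup\dots\cup D_j)\bigr)\le12
\qquad\text{for all }i\le j .
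\end{equation}
For $|S|=1$ this follows at once from the choice of embedding. Let $S=\{x,y\}$.
The edges from $x$ into the component of $G-x$ containing $y$ are consecutive.
They are the edges from $x$ to the $S$-components, and possibly the edge $xy$.
By planarity the $S$-components do not interleave at $x$, and they occur in
opposite cyclic orders at $x$ and at $y$. Number them in this order. The edge
set in (\ref{runs}) then forms at most three runs at each of $x$ and $y$, which
gives the bound.

\begin{lemma}\label{intervals}
Let $p=\pw(G)+1$. There is a path decomposition with at most $5p$ intervals
through any point, and a collection of $S$-components (for various $S$), called
\emph{ordinary}, with these properties.
\begin{enumerate}
\item For each $S$, at most three $S$-components are not ordinary.
\item If $D,D'$ are ordinary and $D$ meets $\partial D'$, then $D'\subsetneq D$.
In particular any two ordinary components are nested or disjoint.
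\item If $D$ is ordinary, $u\in D$ and $v\in\partial D$, then $I_u\subseteq I_v$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof.} For each $S$ with at least three $S$-components, set
aside one with the most vertices and call the others \emph{lesser}. We first
prove property 2 for lesser components $D,D'$. Write $S=\partial D$ and
$S'=\partial D'$, and suppose that $D$ meets $S'$. Any $S'$-component avoiding
$S$ is connected and has a neighbour in $D\cap S'$, so it is a proper subset of
$D$. Thus we need only exclude the possibility that $D'$ meets $S$.

Suppose it does. At most one vertex of $S$ lies outside $D'$, so some other
$S'$-component avoids $S$ and lies in $D$. Hence $S'\subseteq D\cup S$.
Symmetrically $S\subseteq D'\cup S'$. So every $S'$-component other than $D'$
avoids $S$ and is a proper subset of $D$. This includes the one set aside, so
$|D|>|D'|$. Symmetrically $|D'|>|D|$, a contradiction. The statement about
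nesting follows, since a connected set that meets $D'$ and is not contained in
$D'$ must meet $\partial D'$.

Take an optimal path decomposition. For connected $D$ the set
$I_D=\bigcup_{u\in D}I_u$ is an interval. Among the lesser $S$-components set
aside one whose interval starts first and one whose interval ends last. Call
the rest ordinary. Properties 1 and 2 hold.

Simultaneously replace each $I_v$ by the convex hull of $I_v$ and all the $I_D$
with $D$ ordinary and $v\in\partial D$. By property 2 this changes no $I_D$ with
$D$ ordinary. So property 3 holds.

Fix a point $t$, and let $Y$ be the set of vertices whose original intervals
contain $t$. Suppose $t$ has been added to $I_v$, say on the left. Then for some
$S\ni v$ two lesser $S$-components start no later than $t$. Both contain a
neighbour of $v$, so both meet $Y$.

To each $S$ having two lesser components that meet $Y$, assign the set $D\cap Y$
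for one such component $D$. Different sets $S$ receive different subsets of $Y$.
Indeed, if $D'\subsetneq D$ then $\partial D'$ meets $D$, so all lesser
$\partial D'$-components lie in $D$, and $D\cap Y$ is larger than $D'\cap Y$.
The assigned subsets are nonempty and are nested or disjoint, so there are at
most $2p$ of them. Hence $t$ has been added to at most $4p$ intervals. \done

\noindent\emph{Proof of Proposition~\ref{medial}.} Given an ordering
$e_1,e_2,\dots$ of $E$ of width $w$, let $I_v$ run from the first to the last
index of an edge at $v$. If $i\in I_v$, then $v$ is an end of $e_i$ or carries an
angle counted by $\mu(\{e_1,\dots,e_i\})$. This proves the first assertion.

For the second, use Lemma~\ref{intervals}. Let $D$ be $V$ or an ordinary
component, and let $p(D)$ be the largest number of intervals $I_u$, $u\in D$,
through a point. We show by induction on $|D|$ that $E(D)$ has an ordering all
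of whose initial segments have $\mu\le c\,p(D)$, where $c=1302$. The case $D=V$
is the result.

The \emph{children} of $D$ are the maximal ordinary components properly
contained in $D$. Let $D^\circ$ be the rest of $D$. By property 2 and the
connectedness of $D$, each child $D'$ has
$\partial D'\subseteq D^\circ\cup\partial D$, and $\partial D'$ meets $D^\circ$.
Let $q(t)$ be the number of $v\in D^\circ$ with $t\in I_v$.

Partition $E(D)$ into \emph{items}: the sets $E(D')$ for the children $D'$, and
the remaining single edges. Give a single edge $uv$ a time in $I_u\cap I_v$.
Give all children with $\partial D'=S$ one common time, which minimises $q$ on
$\bigcap_{v\in S}I_v$. List the items by time, taking children with the same
$S$ in the order of (\ref{runs}). Order each $E(D')$ by induction.

Let $t$ be the time of some item, so that $q(t)\ge1$. Let $F$ be the union of an
initial segment of the list that contains all items of time less than $t$ and
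none of time greater than $t$. We claim that
\begin{equation}\label{claim}
\mu(F)\le c\,q(t).
\end{equation}
If a child $D'$ has time $t$, then $p(D')+q(t)\le p(D)$, by property 3 and the
choice of $t$. So (\ref{claim}) and the subadditivity of $\mu$ complete the
induction.

To prove the claim put $X=\partial D\cup\{v\in D^\circ:t\in I_v\}$, so that
$|X|\le3q(t)$. A vertex outside $X$ has all or none of its edges in $F$.
Partition $E(D)$ into \emph{bridges}: single edges with both ends in $X$, and
the sets $E(C)$ for components $C\subseteq D$ of $G-X$. Then $F$ is a union of
bridges. By planarity at most $2|X|$ bridges have three or more vertices of
attachment in $X$, and the other bridges have at most $4|X|$ different sets $S$
of attachment.

Each such $S$ meets $D^\circ$ and avoids the children of $D$. By property 2, all
ordinary $S$-components are therefore children of $D$. Let $O_S$ be the union of
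their bridges. By property 1 and (\ref{runs}), both $\mu(O_S)$ and
$\mu(F\cap O_S)$ are at most $48$. At most four other bridges have set of
attachment $S$. So $R=E(D)\sm\bigcup_S O_S$ consists of at most $18|X|$ bridges.

An angle counted by $\mu(F)$ either has exactly one side in one of the sets
$E(D)$, $O_S$, $F\cap O_S$, or lies between two different bridges of $R$. There
are at most $12+384|X|$ angles of the first kind.

For the second kind, delete all edges outside $R$, contract each component $C$
to a point, discard loops, and subdivide the edges within $X$. We obtain a
bipartite plane graph with at most $19|X|$ non-isolated vertices, in which these
angles survive. For a component with $\nu\ge2$ vertices, Euler's formula gives
$\sum(\lambda-2)=2\nu-4$, where $\lambda$ runs over the lengths of its faces. An
angle between different bridges lies in a face with $\lambda\ge4$, and such a
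face has $\lambda/2\le\lambda-2$ angles at $X$. So there are at most $38|X|$
angles of the second kind. Altogether $\mu(F)\le434|X|\le c\,q(t)$. \done

\noindent\textbf{Example} \emph{Searching a planar graph.} The vertex
separation number equals $\pw(G)$ \cite{Kin}. The edge search number lies
between $\pw(G)$ and $\pw(G)+2$ \cite{EST}. For connected $G$ the connected
pathwidth lies between $\pw(G)$ and $2\pw(G)+1$ \cite{Der}. By
Theorem~\ref{main}(i), all three can be approximated within a constant factor
in planar graphs.

\medskip
\noindent\textbf{Example} \emph{Sweeping a diagram.} Apply
Theorem~\ref{main}(ii) to the dual of a van Kampen diagram, counting the
outside as a face. We obtain an order for removing the faces whose longest
frontier is within a constant factor of the best possible for that diagram. No
term involving the area appears. The frontier need not be connected, so this
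does not estimate the filling length of \cite{GR}.

\medskip
\noindent\textbf{Open question} Does pathwidth have a constant ratio in every
class of graphs with an excluded minor? Proposition~\ref{medial} depends on
planarity. Section 4 does not apply directly to vertex separators, because one
vertex can lie in the boundaries of many disjoint sets, and then splitting a
set need not shorten its boundary.

\medskip
\noindent\emph{Remark.} We have not optimised the constants, and those obtained
here are far too large for practical use. We do not know whether planar
pathwidth can be approximated with ratio arbitrarily close to one.

\begin{thebibliography}{99}

\bibitem{BKS} N.~Bansal, D.~Katzelnick and R.~Schwartz.
On approximating cutwidth and pathwidth. In {\em Proc. FOCS}, 2024.

\bibitem{Biedl} T.~Biedl.
Triangulating planar graphs while keeping the pathwidth small.
In {\em Proc. WG}, 2015.

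\bibitem{BGHK} H.~L. Bodlaender, J.~R. Gilbert, H.~Hafsteinsson and T.~Kloks.
Approximating treewidth, pathwidth, frontsize, and shortest elimination tree.
{\em J. Algorithms}, 18:238--255, 1995.

\bibitem{BK} H.~L. Bodlaender and T.~Kloks.
Efficient and constructive algorithms for the pathwidth and treewidth of graphs.
{\em J. Algorithms}, 21:358--402, 1996.

\bibitem{Bonnet} \'E.~Bonnet.
Constant-factor hardness of treewidth and related parameters.
arXiv:2612.04558, 2026.

\bibitem{BR} M.~Bridson and T.~Riley.
Free and fragmenting filling length. {\em J. Algebra}, 307:171--190, 2007.

\bibitem{Der} D.~Dereniowski.
From pathwidth to connected pathwidth.
{\em SIAM J. Discrete Math.}, 26:1709--1732, 2012.

\bibitem{EST} J.~A. Ellis, I.~H. Sudborough and J.~S. Turner.
The vertex separation and search number of a graph.
{\em Inform. and Comput.}, 113:50--79, 1994.

\bibitem{FHL} U.~Feige, M.~Hajiaghayi and J.~R. Lee.
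Improved approximation algorithms for minimum weight vertex separators.
{\em SIAM J. Comput.}, 38:629--657, 2008.

\bibitem{FT} F.~V. Fomin and D.~M. Thilikos.
On self duality of pathwidth in polyhedral graph embeddings.
{\em J. Graph Theory}, 55:42--54, 2007.

\bibitem{GR} S.~Gersten and T.~Riley.
Filling length in finitely presentable groups.
{\em Geom. Dedicata}, 92:41--58, 2002.

\bibitem{GJNW} C.~Groenland, G.~Joret, W.~Nadara and B.~Walczak.
Approximating pathwidth for graphs of small treewidth.
{\em ACM Trans. Algorithms}, 19(2), 2023.

\bibitem{Kin} N.~G. Kinnersley.
The vertex separation number of a graph equals its path-width.
{\em Inform. Process. Lett.}, 42:345--350, 1992.

\bibitem{KPR} P.~Klein, S.~Plotkin and S.~Rao.
Excluded minors, network decomposition, and multicommodity flow.
In {\em Proc. STOC}, pages 682--690, 1993.

\bibitem{LR} T.~Leighton and S.~Rao.
Multicommodity max-flow min-cut theorems and their use in designing
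approximation algorithms. {\em J. ACM}, 46:787--832, 1999.

\bibitem{MS} B.~Monien and I.~H. Sudborough.
Min cut is NP-complete for edge weighted trees.
{\em Theoret. Comput. Sci.}, 58:209--229, 1988.

\bibitem{Parsons} T.~D. Parsons.
Pursuit-evasion in a graph. In {\em Theory and Applications of Graphs},
Lecture Notes in Math. 642, pages 426--441. Springer, 1978.

\bibitem{Racke} H.~R\"acke.
Minimizing congestion in general networks. In {\em Proc. FOCS}, 2002.

\bibitem{SW} T.~Saranurak and D.~Wang.
Expander decomposition and pruning: faster, stronger, and simpler.
In {\em Proc. SODA}, 2019.

\bibitem{ST} P.~D. Seymour and R.~Thomas.
Call routing and the ratcatcher. {\em Combinatorica}, 14:217--241, 1994.

\end{thebibliography}

\end{document}
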